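\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,mdframed}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newenvironment{finite}{\medskip\begin{mdframed}\footnotesize}{\end{mdframed}\medskip}
\newcommand{\cA}{\mathscr{A}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cE}{\mathscr{E}}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\MI}{\mathrm{MI}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\vp}{\varphi}

\begin{document}

\title{The logarithmic law for mutual information\\ in conformal nets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that in every chiral conformal net the vacuum mutual information of two separated intervals is finite, and that after subtracting $\frac c6\log\frac{\eta}{1-\eta}$ it decreases to $-\frac12\log\mu$ as the cross ratio $\eta$ increases to one. Here $c$ is the central charge and $\mu\in[1,\infty]$ is the index of the two-interval inclusion. No free field realization, nuclearity or modular invariance is assumed. For $\mu<\infty$ this proves a formula conjectured by Longo and Xu. In that case we also treat any number of intervals, derive an exact duality between a region and its complement, and identify the logarithmic term as an optimal exponent in hypothesis testing. The proofs use spatial derivatives with respect to a family of weights on the commutants of the local algebras.
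\end{abstract}

\maketitle

\section{Introduction}

The local algebras of a quantum field theory carry no density matrices, but divergences between their states still make sense. Berta, Scholz and Tomamichel~\cite{BST} expressed the sandwiched R\'enyi divergences on a von Neumann algebra through spatial derivatives and recovered Araki's relative entropy in the limit $\alpha\nearrow1$. They suggested that this description, combined with the Bisognano--Wichmann theorem, should lend itself to calculations in field theory. The general theory has since come a long way. Their conjecture on the strong converse exponent is now a theorem~\cite{HM,JL}, and so is the R\'enyi quantum null energy condition~\cite{KR,Fau}. Much less is known about the values these divergences take in interacting theories.

The basic test case is the logarithmic law of Holzhey, Larsen and Wilczek~\cite{HLW} and Calabrese and Cardy~\cite{CC}. It assigns the entropy $\frac c6\log(\ell/\epsilon)$ to an interval of length $\ell$ in a chiral conformal field theory with cutoff $\epsilon$. Without a cutoff it becomes a statement about the mutual information of two intervals that almost touch~\cite{CH}. Longo and Xu~\cite{LX18} proved this statement for free fermions and for nets related to them by inclusions of finite index. They found the constant term $-\frac12\log\mu$ and conjectured that the same formula holds for all completely rational nets. Xu~\cite{Xu} established an associated duality for a large class of models. For a general net, to our knowledge, even finiteness of the mutual information was only available under nuclearity assumptions, which lead to power law bounds~\cite{BDL,HS,PW}.

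In this work we prove, from the axioms of a conformal net alone, that the mutual information $\MI(\eta)$ at cross ratio $\eta$ is finite and that
\begin{align}\label{eq:intro}
\MI(\eta)-\frac c6\log\frac{\eta}{1-\eta}\ \searrow\ -\frac12\log\mu\qquad\text{as }\eta\nearrow1 .
\end{align}
Thus the logarithmic law is an upper bound in every conformal net, and it holds up to a bounded error exactly when $\mu<\infty$. In that case the vacuum mutual information determines both $c$ and $\mu$.

Product states on several intervals with a geometric modular flow are well known~\cite{KL,LMR}. We use this flow to define a weight on the commutant, and we find that the left-hand side of~\eqref{eq:intro} is the relative entropy of the vacuum with respect to this weight. The passage to the commutant is a version of the sum rule in proofs of the quantum null energy condition~\cite{CF,HL}. Positivity of the energy makes the weights monotone in the region, so that~\eqref{eq:intro} becomes a consequence of data processing. The same monotonicity limits how fast the probability of very large likelihood ratios can grow with the region. Comparing this with the growth forced by scale invariance proves finiteness.

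\subsubsection*{Outline} Section~\ref{sec:setup} fixes the notation and collects the tools. The weights are constructed in Section~\ref{sec:weights}, and the main theorem is stated and proved in Section~\ref{sec:mi}. Section~\ref{sec:testing} gives an application to hypothesis testing and a conjecture for the R\'enyi divergences. The proofs of four auxiliary lemmas are in the appendices.

\section{Algebraic setup}\label{sec:setup}

\subsection{Spatial derivative and relative entropy}

Weights are normal, faithful and semifinite. For weights $\chi$ on a von Neumann algebra $\cM\subset\mathscr{B}(\cH)$ and $\chi'$ on its commutant, $\Delta(\chi/\chi')$ denotes the spatial derivative. We use the following facts, see~\cite{Con} and~\cite[Sec.~IX.3]{Tak}.
\begin{enumerate}
\item[(S1)] We have $\Delta(\chi/\chi')^{-1}=\Delta(\chi'/\chi)$. The group $\Delta(\chi/\chi')^{it}$ implements the modular groups $\sigma^\chi_t$ on $\cM$ and $\sigma^{\chi'}_{-t}$ on $\cM'$. Moreover, $\Delta(\chi_1/\chi')^{it}=(D\chi_1:D\chi_2)_t\,\Delta(\chi_2/\chi')^{it}$.
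\item[(S2)] Every strongly continuous unitary group that implements $\sigma^\chi_t$ on $\cM$ equals $\Delta(\chi/\chi')^{it}$ for a unique weight $\chi'$.
\item[(S3)] If $\chi'$ is the state of a cyclic and separating unit vector $\zeta$, then
\[
\chi(aa^*)=\|\Delta(\chi/\chi')^{1/2}a\zeta\|^2\qquad(a\in\cM),
\]
where the norm is $\infty$ outside the domain. The vectors $a\zeta$ for which it is finite form a core. Here $\chi$ may also be any normal positive functional.
\end{enumerate}

Fix a cyclic and separating unit vector $\Omega$, and write $\omega$ for its state on whichever algebra is being considered. Put $\Delta_\chi=\Delta(\chi/\omega)$ and $Z_\chi=-\log\Delta_\chi$. We regard $Z_\chi$ as a random variable whose law is its spectral measure in $\Omega$. The relative entropy is $D(\omega\|\chi)=\Ex Z_\chi$. Since $\Ex e^{-Z_\chi}=\chi(1)$, we have $D(\omega\|\chi)\ge-\log\chi(1)$, and for bounded $\chi$ the negative part of $Z_\chi$ is integrable. We need two tail functions,
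\[
P_\chi(x)=\Pr(Z_\chi>x),\qquad F_\chi(x)=\langle\Omega|(1+e^x\Delta_\chi)^{-1}\Omega\rangle=\Ex\,\frac1{1+e^{x-Z_\chi}} .
\]
They satisfy
\begin{align}\label{eq:PF}
P_\chi(x)\le2F_\chi(x),\qquad F_\chi(2x)\le P_\chi(x)+e^{-x},
\end{align}
and whenever $\Ex|Z_\chi|<\infty$ we have
\begin{align}\label{eq:DF}
D(\omega\|\chi)=\int_\R\big(F_\chi(x)-1_{x<0}\big)\,dx .
\end{align}
Data processing takes the following familiar form.

\begin{lemma}\label{lem:dpi}
Let $\Omega$ be cyclic and separating for $\cN$ and $\cM$, where $\cN\subset\cM$. Let $\chi$ and $\tilde\chi$ be weights or normal positive functionals on $\cM$ and $\cN$, respectively, with $\chi\le\tilde\chi$ on $\cN_+$. Then $F_{\tilde\chi}\le F_\chi$.
\end{lemma}

\begin{proof}
By (S3) we have $\Delta_\chi\le\Delta_{\tilde\chi}$ as forms, and the resolvents are ordered the other way.
\end{proof}

For normal states and a faithful normal conditional expectation $\cE:\cM\to\cN$ we will use the identities~\cite[Thm.~5.15 and Cor.~5.20]{OP}
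\begin{align}
D(\omega\|\chi\circ\cE)&=D(\omega|_\cN\|\chi)+D(\omega\|\omega\circ\cE),\label{eq:petz}\\
D(\omega\|\chi_1\otimes\dots\otimes\chi_n)&=D(\omega\|\omega_1\otimes\dots\otimes\omega_n)+\textstyle\sum_kD(\omega_k\|\chi_k),\label{eq:chain}
\end{align}
where the $\omega_k$ are the marginals of $\omega$.

The next lemma compares an algebra with its commutant. The sum rule~\eqref{eq:sum} is of the type found in~\cite{CF,HL}. We also need it at the level of tails, where no moments are assumed.

\begin{lemma}\label{lem:sum}
Let $\vp$ and $\psi$ be weights on $\cM$ and $\cM'$, and put $K=-\log\Delta(\vp/\psi)$. Then
\begin{align}\label{eq:char}
\Ex e^{itZ_\vp}=\langle e^{-itK}\Omega|e^{itZ_\psi}\Omega\rangle\qquad(t\in\R).
\end{align}
If $\Omega$ is in the domain of $K^2$, there is a constant $C$ such that for $x>0$
\begin{align}\label{eq:tails}
P_\vp(2x)\le6P_\psi(x)+Cx^{-2},\qquad P_\psi(2x)\le6P_\vp(x)+Cx^{-2}.
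\end{align}
In this case $Z_\vp$ is integrable if and only if $Z_\psi$ is, and then
\begin{align}\label{eq:sum}
D(\omega\|\vp)=D(\omega\|\psi)+\langle\Omega|K\Omega\rangle .
\end{align}
\end{lemma}

\begin{finite}
For matrices, $\cH$ is a tensor product and $K=-\log D_\vp\otimes1+1\otimes\log D_\psi$ in terms of the densities. Equation~\eqref{eq:sum} then says that the two marginals of a pure state have the same entropy.
\end{finite}

Tails of $Z_\vp$ can be traded for tests. Bounds of this kind are standard in hypothesis testing, compare~\cite{JOPS}.

\begin{lemma}\label{lem:tests}
Let $\vp$ be a faithful normal state on $\cM$, $x\in\R$ and $\delta>0$.
\begin{enumerate}
\item Every $T\in\cM$ with $0\le T\le1$ satisfies $\omega(T)\le P_\vp(x)+2\sqrt{e^x\vp(T)}$.
\item Some projection $T\in\cM$ satisfies $\omega(T)\ge P_\vp(x)-3\delta$ and $\vp(T)\le2e^{-x}\delta^{-2}$.
\end{enumerate}
\end{lemma}

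\subsection{Conformal nets}

A conformal net $\cA$ assigns von Neumann algebras $\cA(I)$ on $\cH$ to the non-empty, non-dense open intervals $I\subset S^1$. The assignment preserves inclusions, and algebras of disjoint intervals commute. It is covariant under a continuous projective unitary representation $U$ of $\mathrm{Diff}_+(S^1)$, and $U(g)$ commutes with $\cA(I)$ if $g$ is the identity on $I$. The generator $L_0$ of rotations is positive. There is a unique M\"obius invariant vector $\Omega$ up to scalars, and it is cyclic. We assume $\dim\cH>1$. We write $I'$ for the interior of the complement of $I$, and $|I|$ for the length of the \emph{chord} between the endpoints of $I$.

The representation is generated by the stress tensor, $U(\exp f)=e^{iT(f)}$. It has a central charge $c>0$ and obeys
\begin{align}\label{eq:schwarz}
U(g)T(f)U(g)^*=T(g_*f)-\frac c{24\pi}\int f\,Sg\,d\theta,\qquad Sg=\frac{g'''}{g'}-\frac32\Big(\frac{g''}{g'}\Big)^2+\frac{g'^2-1}2 ,
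\end{align}
as well as $\langle\Omega|T(f)\Omega\rangle=0$, see~\cite{FH}. The Schwarzian $Sg$ vanishes where $g$ is M\"obius. Smooth vectors of $L_0$ are preserved by $U(g)$, and by $T(f)$ for smooth $f$.

We recall the standard consequences of the axioms~\cite{GF}. Each $\cA(I)$ is a factor with $\cA(I)'=\cA(I')$, it is generated by the algebras of smaller intervals, and it has $\Omega$ as a cyclic and separating vector. Its modular operator is $e^{-2\pi T(b_I)}$. Here $b_I=-b_{I'}$ is the M\"obius vector field that vanishes at the endpoints of $I$, is positive in $I$, and has slopes $\pm1$ at the endpoints.

An \emph{$n$-interval}, $n\ge2$, is a union $E=I_1\cup\dots\cup I_n$ of intervals with disjoint closures. Its \emph{gaps} $J_1,\dots,J_n$ form the $n$-interval $E'$. The split property holds in every conformal net~\cite{MTW}. It identifies $\cA(E):=\bigvee_k\cA(I_k)$ with $\bigotimes_k\cA(I_k)$, so that the product $\vp_E$ of the vacuum marginals is a faithful normal state on $\cA(E)$.

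The index of $\cA(E')\subset\cA(E)'$ for $n=2$ is denoted by $\mu$. If $\mu<\infty$, the net is strongly additive~\cite{LX04}, meaning that removing a point from $I$ does not change $\cA(I)$. Such nets are called completely rational. For them and every $n$, the inclusion $\cA(E')\subset\cA(E)'$ is irreducible and of index $\mu^{n-1}$~\cite{KLM}. We denote its unique conditional expectation by $\cE$.

Two more facts are proved in Appendix~\ref{app:nets}. The first is a form of the conformal cluster theorem~\cite{FJ}. The second is due to Hollands~\cite{Hol} and Panebianco~\cite{Pan}.

\begin{lemma}\label{lem:cluster}
For every $\varepsilon>0$ there is an arc length $\ell>0$ with the following property. If a M\"obius map carries $I$ and $\tilde I$ into the arcs of length $\ell$ centered at $1$ and $-1$, then all self-adjoint $a\in\cA(I)$ and $b\in\cA(\tilde I)$ satisfy $|\omega(ab)-\omega(a)\omega(b)|\le\varepsilon\|a\Omega\|\|b\Omega\|$.
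\end{lemma}

\begin{lemma}\label{lem:single}
Let $g\in\mathrm{Diff}_+(S^1)$ agree with a M\"obius map near each endpoint of $I=(a,b)$. Then on $\cA(I)$,
\[
D(\omega\circ\Ad U(g)\,\|\,\omega)=-\frac c{12}\int_Ib_I\,Sg\,d\theta+\frac c{12}\log\frac{g'(a)g'(b)|I|^2}{|gI|^2}.
\]
\end{lemma}

\section{Weights on the commutants}\label{sec:weights}

\subsection{Definition}

Let $q:S^1\to S^1$ be a smooth covering of degree $n\ge2$ with $q'>0$ and local inverses $s_1,\dots,s_n$. For a M\"obius vector field $v$ we set
\begin{align}\label{eq:Tq}
T_q(v)=T(q^*v)-\frac c{24\pi}\int v\sum_kSs_k\,d\theta .
\end{align}
For $q(z)=z^n$ these operators are the real linear combinations of $\frac1nL_0+\frac c{24}(n-\frac1n)$ and of the real and imaginary parts of $\frac1nL_n$. They generate a unitary representation $V$ of the universal cover of the M\"obius group with positive energy, which agrees up to phases with $U$ on the lifted diffeomorphisms~\cite{LX04,KL}. Any other $q$ is the composition of $z^n$ with a diffeomorphism. By~\eqref{eq:schwarz} and the chain rule for $S$, the operators $T_q(v)$ are obtained from those for $z^n$ by conjugating with the corresponding unitary. Hence they generate such a representation $V$ as well.

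For an interval $I$, consider the $n$-interval $q^{-1}(I)=I_1\cup\dots\cup I_n$ and put
\[
\cM_I=\cA(q^{-1}(I)),\qquad \vp^q_I=\bigotimes_k\,\omega\circ\Ad U(g_k)\big|_{\cA(I_k)},\qquad K_I=2\pi T_q(b_I),
\]
where $g_k$ is any diffeomorphism that agrees with $q$ on $I_k$. If $q$ is M\"obius on $I_k$, the $k$-th factor of $\vp^q_I$ is the vacuum. All three objects are covariant under $V$. The flow of $q^*b_I$ is conjugate on each $I_k$ to the flow of $b_I$ on $I$, so $e^{-itK_I}$ implements the modular group of $\vp_I^q$. By (S2) we can make the following definition.

\begin{definition}
We denote by $\psi^q_I$ the weight on $\cM_I'$ with $\Delta(\vp^q_I/\psi^q_I)=e^{-K_I}$.
\end{definition}

Since $\Omega$ is a smooth vector of $L_0$, all of Lemma~\ref{lem:sum} applies to the pair $\vp^q_I,\psi^q_I$.

\subsection{Monotonicity}

\begin{proposition}\label{pr:mono}
If $I\subset\tilde I$, then $\psi^q_I\le\psi^q_{\tilde I}$ on the positive elements of $\cM_{\tilde I}'$.
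\end{proposition}

\begin{proof}
It suffices to treat intervals with a common endpoint. In a suitable real coordinate we have $I=(1,\infty)$ and $\tilde I=(0,\infty)$, or the mirror image, which is handled in the same way. Let $P\ge0$ generate the translations in $V$, and write $\Delta=e^{-K_I}$ and $\tilde\Delta=e^{-K_{\tilde I}}$. The group relations give
\[
\Delta=e^{iP}\tilde\Delta e^{-iP},\qquad \tilde\Delta^{it}e^{-iP}\xi=\exp(-ie^{-2\pi t}P)\,\tilde\Delta^{it}\xi .
\]
If $\xi$ is in the domain of $\tilde\Delta^{-1/2}$, the right-hand side of the second identity has a bounded analytic continuation to the strip $0\le\operatorname{Im}t\le\frac12$, because $P\ge0$. Therefore $\tilde\Delta^{-1/2}e^{-iP}\xi=e^{iP}\tilde\Delta^{-1/2}\xi$, and so
\begin{align}\label{eq:iso}
\|\Delta^{-1/2}\xi\|=\|\tilde\Delta^{-1/2}\xi\| .
\end{align}
This is the usual argument for isotony in modular localization~\cite{BGL}.

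Let $\zeta$ be a cyclic and separating vector for $\cM_{\tilde I}$ that implements $\vp^q_{\tilde I}$. On $\cM_I$ it implements $\vp^q_I$. The GNS representation of $\vp^q_{\tilde I}$ is a tensor product of $n$ vacuum representations of $\cA(\tilde I)$, in each of which the vacuum is cyclic for $\cA(I)$. Hence $\zeta$ is also cyclic and separating for $\cM_I$. Let $y\in\cM_{\tilde I}'$ with $\psi^q_{\tilde I}(yy^*)<\infty$. Using (S3) twice and~\eqref{eq:iso}, we find
\[
\psi^q_{\tilde I}(yy^*)=\|\tilde\Delta^{-1/2}y\zeta\|^2=\|\Delta^{-1/2}y\zeta\|^2=\psi^q_I(yy^*).\qedhere
\]
\end{proof}

\subsection{Total mass}

By covariance and the uniqueness in (S2), the number $m_n:=\psi^q_I(1)\in(0,\infty]$ depends neither on $I$ nor on $q$. For $\mu<\infty$ the following normalization goes back to Kawahigashi and Longo~\cite{KL}.

\begin{proposition}\label{pr:mass}
If $\mu<\infty$, then $m_n=\mu^{(n-1)/2}$ and $\psi^q_I=m_n\,\vp^q_{I'}\circ\cE$. If $\mu=\infty$, then $m_2=\infty$.
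\end{proposition}

\begin{proof}
Since $K_{I'}=-K_I$, the modular group of $\psi^q_I$ restricts on $\cM_{I'}\subset\cM_I'$ to that of $\vp^q_{I'}$. By Haagerup's theorem~\cite[Thm.~5.1]{Haa} there is an operator valued weight $\cF:\cM_I'\to\cM_{I'}$ with $\psi^q_I=\vp^q_{I'}\circ\cF$. In the same way $\psi^q_{I'}=\vp^q_I\circ\cF'$. As the algebras are factors, $\cF(1)$ and $\cF'(1)$ are scalars, and both equal $m_n$. Furthermore,
\[
\Delta(\vp^q_{I'}\circ\cF\,/\,\vp^q_I)=e^{K_I}=\Delta(\vp^q_{I'}\,/\,\vp^q_I\circ\cF'),
\]
which is the defining relation of Kosaki's dual, $\cF'=\cF^{-1}$~\cite{Kos}. If $m_n<\infty$, then $\cF/m_n$ is therefore a conditional expectation of index $(\cF/m_n)^{-1}(1)=m_n^2$. In particular, $m_2<\infty$ implies $\mu<\infty$.

If $\mu<\infty$, the inclusion is irreducible, so $\cF$ is a finite multiple of $\cE$~\cite[Thm.~6.6]{Haa}. Hence $\cF=m_n\cE$ and $m_n^2=\mu^{n-1}$.
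\end{proof}

\section{Mutual information}\label{sec:mi}

\subsection{The logarithmic law}

For an $n$-interval $E$ with components $I_k$ and gaps $J_k$ we define
\[
\MI(E)=D(\omega\|\vp_E),\qquad\kappa(E)=\frac c6\log\frac{|I_1|\cdots|I_n|}{|J_1|\cdots|J_n|}.
\]
For $n=2$ the first quantity is the mutual information, and the ratio in the second is $\eta/(1-\eta)$. We say that \emph{the gaps close} along a sequence of $n$-intervals if each gap contains, and shrinks to, one of $n$ fixed distinct points.

\begin{theorem}\label{thm:main}
Let $\cA$ be a conformal net and let $E$ be an $n$-interval.
\begin{enumerate}
\item We have $\MI(E)<\infty$.
\item If each gap of $E$ contains the closure of a gap of the $n$-interval $\tilde E$, then
\[
\MI(\tilde E)-\kappa(\tilde E)\le\MI(E)-\kappa(E).
\]
\item Suppose that $n=2$ or $\mu<\infty$. As the gaps close,
\[
\MI(E)-\kappa(E)\to-\frac{n-1}2\log\mu\in[-\infty,0].
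\]
\item If $\mu<\infty$, then
\[
\MI(E)-\MI(E')=\kappa(E)-\frac{n-1}2\log\mu+D(\omega\|\omega\circ\cE),
\]
where the last relative entropy is taken on $\cA(E)'$.
\end{enumerate}
\end{theorem}

By M\"obius invariance, the case $n=2$ of (1)--(3) is~\eqref{eq:intro}.

\begin{finite}
Suppose that intervals had entropies $H(I)=\frac c6\log(|I|/\epsilon)$ and that purity gave $H(E)=H(E')$. Then $\MI(E)=\sum_kH(I_k)-H(E)$ would satisfy $\MI(E)-\MI(E')=\kappa(E)$. This is part (4) for $\mu=1$. The remaining terms measure the failure of $\cA(E')$ to be the whole commutant of $\cA(E)$.
\end{finite}

\subsection{Finiteness}

Part (1) rests on a tail bound.

\begin{proposition}\label{pr:finite}
For every $2$-interval $E$ we have $P_{\vp_E}(x)=O(x^{-2})$ as $x\to\infty$.
\end{proposition}

\begin{proof}
We place $N=2^{17}$ nearly independent copies of $E$ inside a larger $2$-interval. This multiplies the tail by about $N$. On the other hand, enlarging the region increases the tail by at most a universal factor. All error terms below refer to $x\to\infty$ with the geometry fixed.

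\emph{The geometry.} Write $E=I_1\cup I_2$ and pick a point $p$ in one gap. Choose a covering $q$ of degree two and an interval $I$ such that $E=q^{-1}(I)$ and $q$ is M\"obius on $I_1$, on $I_2$ and on a neighborhood $W$ of $p$. Then $\vp^q_I=\vp_E$. The second preimage $p'$ of $q(p)$ lies in the other gap. Let $d$ be a M\"obius dilation with attracting fixed point $p$ and repelling fixed point $p'$.

Take integers $r_1<\dots<r_N$ so large that the sets $E_i=d^{r_i}E$ lie in $W$, and so far apart that any two of them lie in intervals to which Lemma~\ref{lem:cluster} applies with $\varepsilon=\frac1{2N}$. Neither $p$ nor $p'$ is in the closure of any $E_i$. Hence there is an interval $\tilde I\supset I$ such that $q^{-1}(\tilde I)$ contains all $E_i$, and the two components of each $E_i$ lie in different components of $q^{-1}(\tilde I)$. As $q$ is M\"obius on $W$, the state $\tilde\vp:=\vp^q_{\tilde I}$ restricts to $\vp_{E_i}$ on $\cA(E_i)$. We abbreviate $P=P_{\vp_E}$, $\psi=\psi^q_I$ and $\tilde\psi=\psi^q_{\tilde I}$.

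\emph{Upper bound.} Proposition~\ref{pr:mono} and Lemma~\ref{lem:dpi} give $F_{\tilde\psi}\le F_\psi$. Combining this with~\eqref{eq:PF} and~\eqref{eq:tails}, we get
\begin{align}
P_{\tilde\vp}(8x)&\le6P_{\tilde\psi}(4x)+O(x^{-2})\le12F_\psi(4x)+O(x^{-2})\notag\\
&\le12P_\psi(2x)+O(x^{-2})\le72P(x)+O(x^{-2}).\label{eq:upper}
\end{align}

\emph{Lower bound.} Lemma~\ref{lem:tests}(2) at level $2x$ with $\delta=e^{-x/4}$ yields a projection $T\in\cA(E)$ with
\[
t:=\omega(T)\ge P(2x)-3e^{-x/4},\qquad\vp_E(T)\le2e^{-3x/2}.
\]
By Lemma~\ref{lem:tests}(1) we have $t\to0$, so we may assume $Nt\le\frac12$. The projections $T_i=\Ad U(d^{r_i})(T)\in\cA(E_i)$ commute. They satisfy $\omega(T_i)=t$ and $\tilde\vp(T_i)=\vp_E(T)$, as well as $\omega(T_iT_j)\le t^2+\frac t{2N}$ for $i\neq j$. For $R=\bigvee_iT_i$, inclusion-exclusion and the union bound give
\[
\omega(R)\ge Nt-\frac{N^2}2\Big(t^2+\frac t{2N}\Big)\ge\frac{Nt}2,\qquad\tilde\vp(R)\le2Ne^{-3x/2}.
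\]
Applying Lemma~\ref{lem:tests}(1) to $R$ and $\tilde\vp$ at level $x$, we obtain
\begin{align}\label{eq:lower}
\frac N2P(2x)\le P_{\tilde\vp}(x)+O(e^{-x/4}).
\end{align}

\emph{Conclusion.} Equation~\eqref{eq:lower} at $8x$ and~\eqref{eq:upper} give $P(16x)\le\frac{144}NP(x)+O(x^{-2})$. Since $256\cdot144\le N/2$, the locally bounded function $h(x)=x^2P(x)$ obeys $h(16x)\le\frac12h(x)+O(1)$ for large $x$. Hence it is bounded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(1)]
For $n=2$ this follows from Proposition~\ref{pr:finite}. For larger $n$, write $E=E_0\cup I_n$. By~\eqref{eq:petz}, $\MI(E)$ is the sum of $\MI(E_0)$ and the mutual information between $\cA(E_0)$ and $\cA(I_n)$. The latter is finite by data processing, because $E_0$ lies in an interval whose closure is disjoint from that of $I_n$. The claim follows by induction.
\end{proof}

\subsection{An exact identity}

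We call a pair $(q,I)$ \emph{adapted} to $E$ if $E=q^{-1}(I)$ and $q$ is M\"obius on a neighborhood of the closure of each gap of $E$. Such pairs exist: map each gap onto $I'$ by a M\"obius map and interpolate on the components of $E$.

\begin{proposition}\label{pr:identity}
If $(q,I)$ is adapted to $E$, then $Z_{\psi^q_I}$ is integrable and
\[
\MI(E)-\kappa(E)=D(\omega\|\psi^q_I).
\]
\end{proposition}

\begin{proof}
Let $I=(a,b)$ and let $s_k$ map $I$ onto $I_k$. We extend $s_k$ from a neighborhood of the closure of $I$ to a diffeomorphism. Transporting from $\cA(I_k)$ to $\cA(I)$ with $U(s_k)$ and using Lemma~\ref{lem:single}, we see that the relative entropy of $\omega$ with respect to the $k$-th factor of $\vp^q_I$ is
\[
d_k=-\frac c{12}\int_Ib_I\,Ss_k\,d\theta+\frac c{12}\log\frac{s_k'(a)s_k'(b)|I|^2}{|I_k|^2}.
\]
The Schwarzians of the local inverses vanish on $I'$. By~\eqref{eq:Tq}, the integral terms therefore add up to $\langle\Omega|K_I\Omega\rangle$.

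Let $u$ and $v$ be the endpoints of $J_k$. Since $q$ is M\"obius on $J_k$ and $|I'|=|I|$, we have $|I|^2=q'(u)q'(v)|J_k|^2$. Each endpoint of $E$ belongs to exactly one gap, so
\[
\prod_ks_k'(a)s_k'(b)|I|^2=\prod_k|J_k|^2 .
\]
The logarithmic terms thus add up to $-\kappa(E)$. By~\eqref{eq:chain},
\[
D(\omega\|\vp^q_I)=\MI(E)+\sum_kd_k=\MI(E)-\kappa(E)+\langle\Omega|K_I\Omega\rangle .
\]
This is finite by part (1) of the theorem, and the sum rule~\eqref{eq:sum} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(2)--(4)]
For (2) we first move all left endpoints of the gaps and then all right endpoints. In either step, each gap $J_k$ shares an endpoint, on the same side for all $k$, with the smaller gap $\tilde J_k$. Choose intervals $I\subset\tilde I$ whose complements are in the same relative position. M\"obius maps act transitively on oriented triples of points, so one of them carries $J_k$ to $I'$ and $\tilde J_k$ to $\tilde I'$. Interpolating gives a single covering $q$ such that $(q,I)$ and $(q,\tilde I)$ are adapted to the two regions. Proposition~\ref{pr:mono}, Lemma~\ref{lem:dpi} and~\eqref{eq:DF} give $D(\omega\|\psi^q_{\tilde I})\le D(\omega\|\psi^q_I)$, and we conclude with Proposition~\ref{pr:identity}.

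For (3), note that $\MI(E)-\kappa(E)\ge-\log m_n$ for every $E$ by Proposition~\ref{pr:identity}. In view of (2) and Proposition~\ref{pr:mass}, it suffices to approach this value along one sequence whose gaps close at the given points $p_1,\dots,p_n$. Choose a covering $q$ that is M\"obius near each $p_k$ and maps all of them to one point $o$. Let the intervals $I^{(j)}$, $j\ge0$, increase to $S^1\setminus\{o\}$, with $o$ outside their closures. We take $I^{(0)}$ so large that all pairs $(q,I^{(j)})$ are adapted. Put $\cN_j=\cM_{I^{(j)}}'$ and $\psi_j=\psi^q_{I^{(j)}}$.

The algebras $\cN_j$ decrease, and their intersection commutes with the algebras of the $n$ arcs between the points $p_k$. It is therefore trivial, by factoriality if $n=2$ and by strong additivity if $\mu<\infty$.

Let $0\neq\chi\le\psi_0$ be a normal positive functional on $\cN_0$, and let $\chi_j$ be its restriction to $\cN_j$. Any weak cluster point of a bounded sequence $a_j\in\cN_j$ is a scalar. Hence $\|\chi_j-\chi(1)\omega\|\to0$, with the norm taken on $\cN_j$. Now $\Delta_{\chi_j}^{1/2}\Omega$ is the representative of $\chi_j$ in the natural cone of $(\cN_j,\Omega)$, so the Powers--St\o rmer inequality gives
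\[
\big\|\big(\Delta_{\chi_j}^{1/2}-\chi(1)^{1/2}\big)\Omega\big\|^2\le\|\chi_j-\chi(1)\omega\|\to0 .
\]
Since $\chi_j\le\psi_j$ by Proposition~\ref{pr:mono}, Lemma~\ref{lem:dpi} yields
\[
F_{\psi_j}(x)\le F_{\chi_j}(x)\to\frac1{1+e^x\chi(1)}.
\]
We also have $F_{\psi_j}\le F_{\psi_0}$. Fatou's lemma applied to~\eqref{eq:DF} now shows that $\limsup_jD(\omega\|\psi_j)\le-\log\chi(1)$. A normal weight is the supremum of the normal functionals it dominates, so $\chi(1)$ can be taken arbitrarily close to $m_n$. This proves (3).

For (4), an adapted pair has $\vp^q_{I'}=\vp_{E'}$, so Proposition~\ref{pr:mass} gives
\begin{align}\label{eq:psiE}
\psi^q_I=\psi_E:=\mu^{(n-1)/2}\,\vp_{E'}\circ\cE .
\end{align}
Insert this into Proposition~\ref{pr:identity} and use~\eqref{eq:petz}.
\end{proof}

\section{Application to hypothesis testing}\label{sec:testing}

Suppose we are given one copy of the field in the region $E$ and must decide whether its state is the vacuum or the product of the vacuum marginals. For $0<\varepsilon<1$, the optimal error of the second kind is
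\[
\beta_\varepsilon(E)=\inf\{\vp_E(T):T\in\cA(E),\ 0\le T\le1,\ \omega(T)\ge1-\varepsilon\}.
\]
Stein's lemma and its strong converse hold here, with the closing of the gaps in place of the limit of many copies.

\begin{theorem}
Let $\mu<\infty$ and $0<\varepsilon<1$. As the gaps close,
\[
-\log\beta_\varepsilon(E)=\kappa(E)+O\big(\sqrt{\kappa(E)}\big).
\]
\end{theorem}

\begin{proof}
Let $f$ be the vector field equal to $b_{I_k}$ on $I_k$ and to $-b_{J_k}$ on $J_k$. It is $C^1$, and $u=f''+f$ is piecewise constant. Its values are $-\cot\frac\ell2$ on a component and $\cot\frac\ell2$ on a gap of arc length $\ell$. Thus $\hat f_m=\hat u_m/(1-m^2)=O(|m|^{-3})$, and the norm $\sum_m(1+|m|^{3/2})|\hat f_m|$ is finite. By Carpi and Weiner~\cite{CW}, $T(f)$ is essentially self-adjoint on the domain of $L_0$ for all vector fields of finite norm, and $e^{iT(f)}$ is strongly continuous in $f$ with respect to this norm.

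Mollifying $f-b_{I_k}$, we approximate $f$ by smooth fields that equal $b_{I_k}$ on any given compact part of $I_k$. The same applies to the gaps. Hence $e^{-2\pi itT(f)}$ implements $\sigma^{\vp_E}_t$ on $\cA(E)$ and $\sigma^{\vp_{E'}}_{-t}$ on $\cA(E')$. By~\eqref{eq:psiE}, so does $\Delta(\vp_E/\psi_E)^{it}$. These two algebras generate $\mathscr{B}(\cH)$, and therefore
\[
-\log\Delta(\vp_E/\psi_E)=2\pi T(f)+a
\]
for a constant $a$. Differentiating~\eqref{eq:char} at $t=0$ and comparing with Proposition~\ref{pr:identity} shows that $a=\kappa(E)$. Another application of~\eqref{eq:char} gives
\begin{align}\label{eq:conc}
\big|\Ex e^{it(Z_{\vp_E}-\kappa(E))}-1\big|\le|t|\big(2\pi\|T(f)\Omega\|+\Ex|Z_{\psi_E}|\big).
\end{align}

As the gaps close, $\Ex|Z_{\psi_E}|\le D(\omega\|\psi_E)+2\psi_E(1)$ stays bounded by Theorem~\ref{thm:main}(3). Moreover, $|\hat u_m|\le C\sum_k\min\{1,(m|J_k|)^{-1}\}$ for $m\ge2$, with a uniform constant $C$. This implies
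\[
\|T(f)\Omega\|^2=\frac c{12}\sum_{m\ge2}(m^3-m)|\hat f_m|^2=O\Big(\sum_k\log\frac1{|J_k|}\Big)=O(\kappa(E)).
\]
The truncation inequality for characteristic functions turns~\eqref{eq:conc} into
\[
\Pr\big(|Z_{\vp_E}-\kappa(E)|>y\big)\le C'\sqrt{\kappa(E)}/y .
\]
Now apply the two parts of Lemma~\ref{lem:tests} at the levels $\kappa(E)\pm L\sqrt{\kappa(E)}$, with $\delta=\varepsilon/6$ and $L$ sufficiently large depending on $\varepsilon$.
\end{proof}

Two questions remain open. For $\mu=\infty$, Theorem~\ref{thm:main} bounds the coefficient of the logarithm by $\frac c6$ but does not determine it. The second question concerns the Araki--Masuda divergences $D_\alpha$ of~\cite{BST}. For $\frac12\le\alpha<1$ they lie below the relative entropy and so inherit our upper bound. Treating the two intervals heuristically as the halves of a thermofield double state suggests more. We conjecture that for $\mu<\infty$, $n=2$ and $\frac12\le\alpha<2$,
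\[
\lim_{\eta\nearrow1}\frac{D_\alpha(\omega\|\vp_E)}{\kappa(E)}=\frac1{2-\alpha}.
\]
Theorem~\ref{thm:main} establishes the case $\alpha=1$.

\appendix

\section{Tails of the likelihood ratio}

\begin{proof}[Proof of Lemma~\ref{lem:sum}]
By (S1) we have $\Delta_\vp^{it}\Omega=(D\vp:D\omega)_t\Omega$ and $e^{-itK}=(D\vp:D\omega)_t\Delta_\psi^{-it}$. Hence $\Delta_\vp^{it}\Omega=e^{-itK}\Delta_\psi^{it}\Omega$, which implies~\eqref{eq:char}. If $\Omega$ is in the domain of $K^2$, it follows that, uniformly in $t\in\R$,
\begin{align}\label{eq:taylor}
\Ex e^{itZ_\vp}-\Ex e^{itZ_\psi}=it\langle K\Omega|e^{itZ_\psi}\Omega\rangle+O(t^2).
\end{align}
Let $G(y)=\int h(k)e^{iky}dk$ be smooth, with values in $[0,1]$, supported in $(1,8)$ and equal to one on $[2,4]$. Setting $t=k/x$ in~\eqref{eq:taylor} and integrating against the Schwartz function $h$, we find
\[
\Ex G(Z_\vp/x)-\Ex G(Z_\psi/x)=x^{-1}\langle K\Omega|G'(Z_\psi/x)\Omega\rangle+O(x^{-2}).
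\]
With $w=\Pr(x<Z_\psi\le8x)$ we have $\|G'(Z_\psi/x)\Omega\|\le\|G'\|_\infty\sqrt w$. Therefore
\[
\Pr(2x<Z_\vp\le4x)\le w+C_1x^{-1}\sqrt w+C_1x^{-2}\le2w+C_2x^{-2}.
\]
Summing over $x,2x,4x,\dots$ counts each value of $Z_\psi$ at most three times and gives the first bound in~\eqref{eq:tails}. The second follows on exchanging the roles of $\cM$ and $\cM'$. Using $G(-y)$ gives the same bounds for the lower tails, so $Z_\vp$ and $Z_\psi$ are integrable together. In that case, differentiating~\eqref{eq:taylor} at $t=0$ gives~\eqref{eq:sum}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tests}]
Let $\xi=1_{(x,\infty)}(Z_\vp)\Omega$, so that $\|\xi\|^2=\langle\Omega|\xi\rangle=P_\vp(x)$. For (1), we use (S3) and $T^2\le T$ to estimate
\[
\omega(T)=\langle T\Omega|\xi\rangle+\langle\Delta_\vp^{1/2}T\Omega|\Delta_\vp^{-1/2}(\Omega-\xi)\rangle\le\tfrac12\omega(T)+\tfrac12P_\vp(x)+\sqrt{e^x\vp(T)} .
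\]
For (2), note that $\|\Delta_\vp^{1/2}\xi\|^2\le e^{-x}$. Approximating $\xi$ in the graph norm, we find $a\in\cM$ with
\[
\vp(aa^*)\le2e^{-x},\qquad2\operatorname{Re}\omega(a)-\|a\Omega\|^2\ge P_\vp(x)-\delta .
\]
The projection $T=1_{(\delta,\infty)}(|a^*|)$ satisfies $\vp(T)\le\vp(aa^*)\delta^{-2}$ and $\|(1-T)a\|\le\delta$. The claim follows from
\[
2\operatorname{Re}\omega(a)\le2\|T\Omega\|\|a\Omega\|+2\delta\le\omega(T)+\|a\Omega\|^2+2\delta .\qedhere
\]
\end{proof}

\section{Two facts about conformal nets}\label{app:nets}

\begin{proof}[Proof of Lemma~\ref{lem:cluster}]
We may assume that $a$ and $b$ are localized in the two arcs, that $\omega(a)=\omega(b)=0$, and that $\|a\Omega\|,\|b\Omega\|\le1$. Define $h(z)=\langle a\Omega|z^{L_0}b\Omega\rangle$ for $|z|\le1$ and $h(z)=\langle b\Omega|z^{-L_0}a\Omega\rangle$ for $|z|\ge1$. By locality, the two definitions agree on the unit circle outside the arc of length $2\ell$ centered at $-1$. Thus $h$ is holomorphic and bounded by one on the complement of that arc, with $h(0)=0$ and $h(1)=\omega(ab)$. As $\ell\to0$, every sequence of such functions has a subsequence that converges locally uniformly on $\mathbb{C}\setminus\{-1\}$. The limit is bounded and holomorphic, hence constant, hence zero. Therefore $h(1)\to0$ uniformly in $a$ and $b$.
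\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:single}]
Both sides depend only on $g|_I$ and are unchanged if we apply M\"obius maps to the source or the target. Passing to the real line, we may take $I=(0,\infty)$ and assume that $g$ is the identity outside a compact set. With $w=g''/g'$ the Schwarzian is $w'-\frac12w^2$. After an integration by parts, the claim becomes
\[
d_0=\frac c{24}\int_0^\infty x\,w^2\,dx,
\]
where $d_t$ and $\bar d_t$ denote $D(\omega\circ\Ad U(g)\|\omega)$ on $(t,\infty)$ and $(-\infty,t)$. For any $g$ that equals one and the same translation near $\pm\infty$, Lemma~\ref{lem:sum} for the vector $U(g)^*\Omega$ and~\eqref{eq:schwarz} give
\begin{align}\label{eq:line}
d_t-\bar d_t=\frac c{24}\int_\R(x-t)\,w^2\,dx ,
\end{align}
provided that one of the two terms on the left is finite.

We modify $g$ in two ways that cost arbitrarily little on the right-hand side. First, $\int_0^\delta y\,v(y)^2dy$ can be made arbitrarily small among functions $v\in C_c^\infty(0,\delta)$ with a prescribed integral: take $v$ proportional to a smoothed version of $1/y$ on a range of large logarithmic length. We may therefore cut off $w$ just to the left of $0$ and restore $\int w=0$ inside $(-\delta,0)$, with an arbitrarily small cost for the weight $|x|$ or, alternatively, for the weight $x+\delta$. The new map is a translation on $(-\infty,-\delta)$ and the identity near $+\infty$. Second, the mismatch between these two translations can be removed by adding to $w$ a term of size $O(X^{-2})$ on $(X,2X)$ or, alternatively, on $(-2X,-X)$. This costs $O(X^{-2})$.

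With the weight $x+\delta$ and the correction on $(X,2X)$, the modified map has $\bar d_{-\delta}=0$ and agrees with $g$ on $(0,X)$. By~\eqref{eq:line} and data processing, the relative entropy for $g$ on $(0,X)$ is at most $\frac c{24}\int_0^\infty(x+\delta)w^2\,dx+O(X^{-2})$, up to an arbitrarily small error. Relative entropy is continuous along increasing families of algebras~\cite[Cor.~5.12]{OP}. Letting $X\to\infty$ and $\delta\to0$ proves the upper bound on $d_0$.

With the weight $|x|$ and the correction on $(-2X,-X)$, the value of $d_0$ is unchanged. The lower bound then follows from~\eqref{eq:line} at $t=0$ and $\bar d_0\ge0$.
\end{proof}

\end{document}
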